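# Frame flows on all covers mix at the rate of the graph spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a Zariski dense geometrically finite, or more generally strongly positively recurrent, group of isometries of a rank one symmetric space. We prove that on every finite cover the frame flow mixes with error $Ce^{-c\lambda_1t}$. Here $\lambda_1$ is the spectral gap of the Schreier graph of the cover, and $c,C$ do not depend on the cover. The same estimate holds for every unitary representation of Γ. For convex cocompact groups the dependence on $\lambda_1$ is optimal. For congruence covers this removes the polynomial loss in the level, the coprimality condition and the trace field hypotheses from Sarkar's theorems.

## 1. Introduction

### Setting

Let $X$ be a real, complex, quaternionic or octonionic hyperbolic space with maximal sectional curvature $-1$, and let $G=\mathrm{Isom}(X)^\circ$. Let $A=\{a_t\}$ be the group of unit speed transvections along a geodesic through $o\in X$. Let $M$ be the centralizer of $A$ in the stabilizer of $o$.

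Throughout, $\Gamma<G$ is discrete, torsion-free and Zariski dense, with limit set $\Lambda$ and critical exponent $\delta$. For a closed ball $K\subset X$, let $\Gamma_K$ be the set of $\gamma\in\Gamma$ such that some geodesic segment from $K$ to $\gamma K$ meets $\Gamma K$ only inside $K\cup\gamma K$. We assume that Γ is *strongly positively recurrent* [ST]: for every sufficiently large $K$,
$$\sum_{\gamma\in\Gamma_K}e^{-(\delta-\beta_0)d(o,\gamma o)}<\infty\quad\text{for some }\beta_0>0.\tag{1.1}$$
All geometrically finite groups satisfy this, and so do some geometrically infinite ones [DOP, ST]. The Bowen–Margulis–Sullivan (BMS) measure $m$ on $\Gamma\backslash G$ is then finite [ST], and we normalize it to have mass one.

### Previous results

Let $X$ be real hyperbolic $n$-space and let Γ lie in an arithmetic lattice over a totally real field $\mathbb K$. The best known bound for the mixing error on the congruence cover of level $\mathfrak q$, for arbitrary $\delta$, is
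$$C\,N(\mathfrak q)^Ce^{-\eta t}\|\phi\|_{C^r}\|\psi\|_{C^r}.\tag{1.2}$$
Oh–Winter [OW] proved it for $n=2$. Sarkar proved it for convex cocompact groups, first for the geodesic flow [S19] and then for the frame flow [S22]. He recently treated groups with cusps [S26].

These theorems require $\mathfrak q$ to be coprime to a fixed ideal, and square-free in some cases. They also require the trace field to be $\mathbb K$. With cusps and $\mathbb K\ne\mathbb Q$, [S26] needs a further assumption on the coding and excludes $n=3$. For large $\delta$, representation theory gives uniform mixing [MO, EO].

For general covers of Schottky surfaces, Soares [So] showed that two-sided $\epsilon$-expansion gives a strip of width $e^{-c/\epsilon}$ without new resonances. He used the uniform high frequency estimate of Magee–Naud [MN].

For a single manifold of infinite volume, exponential mixing of the frame flow is known in the geometrically finite real hyperbolic case [SW, LPS] and in the convex cocompact rank one case [CS]. For the geodesic flow it is known for geometrically finite rank one manifolds [St, LP, Kh].

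### New results

Fix $\alpha\in(0,1]$, a finite set $S\subset\Gamma$ and a left invariant Riemannian metric on $G$. For a unitary representation $(\rho,H)$ of Γ, of any dimension, put
$$\mathcal E(v)=\sum_{s\in S}|\rho(s)v-v|^2,\qquad \lambda(\rho)=\inf_{|v|=1}\mathcal E(v)\le4|S|.$$
Let $C^\alpha(\rho)$ be the space of maps $\phi:G\to H$ with $\phi(\gamma g)=\rho(\gamma)\phi(g)$ and
$$\|\phi\|_\alpha=\sup|\phi|+\sup_{g\ne g'}\frac{|\phi(g)-\phi(g')|}{d(g,g')^\alpha}<\infty.$$
Write $\mathrm{Cor}_{\phi,\psi}(t)=\int\langle\phi(ga_t),\psi(g)\rangle\,dm(g)$.

**Theorem A.** There are $c,C>0$, depending only on $\Gamma,S,\alpha$, such that the following hold for all $t\ge0$.

(a) For every unitary representation $\rho$ and all $\phi,\psi\in C^\alpha(\rho)$,
$$|\mathrm{Cor}_{\phi,\psi}(t)|\le Ce^{-c\lambda(\rho)t}\|\phi\|_\alpha\|\psi\|_\alpha .$$
If $\psi$ has mean zero on every $M$-orbit, then $\lambda(\rho)$ may be replaced by $1$.

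(b) For scalar functions $\phi,\psi$ on $\Gamma\backslash G$,
$$|\mathrm{Cor}_{\phi,\psi}(t)-m(\phi)\overline{m(\psi)}|\le Ce^{-ct}\|\phi\|_\alpha\|\psi\|_\alpha .$$

**Theorem B.** Suppose $S$ generates Γ. There are a constant $C$ and numbers $\lambda_T>0$, for $T\geq 0$, with the following property. If $\lambda(\rho)<\lambda_T$, then some $\phi\in C^\alpha(\rho)$ with $\|\phi\|_\alpha\le C$ satisfies $\mathrm{Re}\,\mathrm{Cor}_{\phi,\phi}(t)\ge1/2$ for $0\le t\le T$. If Γ is convex cocompact, one can take $\lambda_T=c/(1+T)$.

Now let $S$ generate Γ and let $\Gamma'<\Gamma$ be a proper subgroup of finite index, not necessarily normal. Let $m'$ be its BMS probability measure. The spectral gap of its Schreier graph is $\lambda_1(\Gamma')=\lambda(\ell^2_0(\Gamma'\backslash\Gamma))$.

A function $\phi$ on $\Gamma'\backslash G$ defines $\tilde\phi:G\to\ell^2(\Gamma'\backslash\Gamma)$ by $\tilde\phi(g)(\Gamma'\gamma)=\phi(\gamma g)$. We use normalized counting measure on $\Gamma'\backslash\Gamma$, so $\|\tilde\phi\|_\alpha$ is at most the usual Hölder norm of $\phi$.

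**Corollary C.** With $c,C$ independent of $\Gamma'$,
$$\Big|\int\phi(ga_t)\overline{\psi(g)}\,dm'-m'(\phi)\overline{m'(\psi)}\Big|\le Ce^{-c\lambda_1(\Gamma')t}\|\tilde\phi\|_\alpha\|\tilde\psi\|_\alpha .\tag{1.3}$$
A family of covers mixes exponentially in these norms, with uniform constants, if and only if its Schreier graphs are expanders.

**Corollary D.** Let $\mathbb K$ be any number field. Suppose Γ is the quotient by a finite normal subgroup of a finitely generated group $\tilde\Gamma<\mathrm{SL}_d(\mathcal O_{\mathbb K})$ with connected semisimple Zariski closure $\mathbf G$. Let $\Gamma(\mathfrak q)$ be the image in Γ of the kernel of reduction modulo $\mathfrak q$.

Then (1.3) holds with $c\lambda_1(\Gamma')$ replaced by a fixed $\eta>0$, for all square-free $\mathfrak q$ and all $\Gamma'\supset\Gamma(\mathfrak q)$. It holds for all nonzero $\mathfrak q$ whenever the congruence quotients of $\tilde\Gamma$ are expanders, in particular when $\mathbb K=\mathbb Q$ and $\mathbf G$ is absolutely almost simple.

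These statements go beyond the earlier ones in three ways.

1. The factor $N(\mathfrak q)^C$, which makes (1.2) trivial until times of order $\log N(\mathfrak q)$, disappears. So do the coprimality condition, the trace field hypothesis and the extra assumption of [S26].
2. No arithmetic is needed, and the rate is linear in the graph gap. For convex cocompact Γ, Theorem B shows that the time scale $1/\lambda_1$ is exact. This is a dynamical analogue of the Brooks–Burger theorem.
3. To my knowledge, even Theorem A(b) is new for cusped manifolds of infinite volume that are not real hyperbolic, and for geometrically infinite groups.

We prove no new expansion result. The square-free condition therefore remains wherever expansion at general level is unknown.

### Method

We first write a weighted piece of the Patterson–Sullivan measure as the stationary measure of independent contractions, whose alphabet contains any prescribed finite set of contractions. The greedy construction follows an idea of Connell–Muchnik [CM] and of the appendix of [LNP].

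We then prove a form of Dolgopyat's estimate [Do] by an energy inequality, which needs no doubling property and covers all frequencies. As in [OW], the twist is harmless because it is constant on each branch. The freedom in the alphabet replaces the flattening and quasirandomness arguments of earlier work. The passage to the flow uses Laplace transforms, as in [Po].

## 2. Preliminaries

Constants $c,C>0$ depend only on $\Gamma,S,\alpha$ and may change from line to line. Let $(\mu_y)_{y\in X}$ be the Patterson–Sullivan density. We use three standard facts (see [Ro]).

* **(F1)** The geodesic flow on $(\Gamma\backslash G/M,m)$ is ergodic. Hence, for $\mu_o$-almost every $\xi$, every ray ending at $\xi$ equidistributes to $m$.
* **(F2)** The shadow from $o$ of the ball of radius $r$ about $\gamma o$ has $\mu_o$-measure at most $C_re^{-\delta d(o,\gamma o)}$.
* **(F3)** The pairs of fixed points of loxodromic elements of Γ are dense in $\Lambda\times\Lambda$.

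### Boundary coordinates

Write $\mathfrak g=\bigoplus_{|j|\le2}\mathfrak g_j$, where $\mathrm{Ad}(a_t)=e^{-jt}$ on $\mathfrak g_j$. Then $\mathfrak g_0$ is the Lie algebra of the connected group $L=MA$, and $\mathfrak g_{\pm2}=[\mathfrak g_{\pm1},\mathfrak g_{\pm1}]$. By the Jacobi identity, $[\mathfrak g_{-1},\mathfrak g_1]+\sum_{j\ne0}\mathfrak g_j$ is an ideal. Since $\mathfrak g$ is simple,
$$[\mathfrak g_{-1},\mathfrak g_1]=\mathfrak g_0.\tag{2.1}$$
For $\vartheta\in M$, put $|\vartheta a_t|=e^{-t}$.

Let $N=\exp(\mathfrak g_1+\mathfrak g_2)$ and $\bar N=\exp(\mathfrak g_{-1}+\mathfrak g_{-2})$. Let $0$ and $\infty$ be the forward and backward endpoints of $a_to$. Identify $N$ with $\partial X\setminus\{\infty\}$ by $x\mapsto x(0)$, where $g(\xi)$ denotes the boundary action. After conjugating Γ, we assume $0,\infty\in\Lambda$.

If $x\in N$ and $g(x)\neq\infty$, there is a unique decomposition
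$$gx=g(x)\,D(g,x)\,\bar n_{g,x}\in NL\bar N.$$
Uniqueness gives
$$D(gh,x)=D(g,h(x))D(h,x),\qquad \bar n_{gh,x}=D(h,x)^{-1}\bar n_{g,h(x)}D(h,x)\,\bar n_{h,x}.\tag{2.2}$$
With $D=D(g,x)$ and $\bar n=\bar n_{g,x}$, it also gives
$$g(xy)=g(x)\,D\,\bar n(y)\,D^{-1},\qquad D(g,xy)=D\cdot D(\bar n,y).\tag{2.3}$$

An $M$-invariant inner product on $\mathfrak g_1$ defines a left invariant Carnot–Carathéodory distance $d_N$ on $N$. In the real hyperbolic case it is Euclidean. Let $B_r$ be the open ball of radius $r$ about $0$, and let $B=B_1$. Any two points of $\bar B$ are joined inside $\bar B$ by a horizontal path of length at most $2$. We write $|\nabla F|$ for the operator norm of the horizontal derivative of $F$.

Let $U(y)$ be the $\mathfrak g_1$-component of $\log y$, and $V(\bar n)$ the $\mathfrak g_{-1}$-component of $\log\bar n$. For $U\in\mathfrak g_1$,
$$\mathrm{Ad}(\bar n)U\in U+[V(\bar n),U]+\mathrm{Lie}(\bar N).$$
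So at $y=0$, in the direction $U$, the maps $y\mapsto\bar n(y)$ and $y\mapsto D(\bar n,y)$ have derivatives $U$ and $[V(\bar n),U]$. By (2.3), $g$ multiplies horizontal lengths at $x$ by $|D(g,x)|$. The $\mathfrak g_2$-component of $\log y$ is $O(d_N(0,y)^2)$, so for small $y$
$$D(\bar n,y)=\exp\big([V(\bar n),U(y)]+O(d_N(0,y)^2)\big),\tag{2.4}$$
uniformly for $\bar n$ in compact sets.

For $\xi\ne x$, let $\bar n[x,\xi]\in\bar N$ be the unique element with $x\,\bar n[x,\xi]^{-1}(\infty)=\xi$. It depends smoothly and rationally on $(x,\xi)$. It stays in a fixed compact set when $\xi$ is outside the open unit ball about $x$. Moreover $\bar n_{g,x}=\bar n[x,g^{-1}(\infty)]$.

This gives **bounded distortion**: if $g^{-1}(\infty)\notin B_{r+1}$, the logarithmic horizontal derivative of $D(g,\cdot)$ is at most $C$ on $\bar B_r$.

Put $\|g\|=\sup_{\bar B}|D(g,\cdot)|$. Call $\gamma\in\Gamma$ **admissible** if $\gamma(B_2)\subset B$ and $\|\gamma\|\le1/2$. Admissible elements form a semigroup, on which
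$$c\|w\|\|w'\|\le\|ww'\|\le\|w\|\|w'\|.\tag{2.5}$$

Finally, the Radon measure $d\mu(x)=\frac{d\mu_{xo}}{d\mu_o}(x)\,d\mu_o(x)$ on $N$ satisfies
$$d\mu(\gamma(x))=|D(\gamma,x)|^\delta d\mu(x)\qquad(\gamma\in\Gamma).$$

### A lemma on sequences

**Lemma 2.1.** Let $0<\theta<1\le\kappa$ and $j\ge1$. Suppose that for all $k\ge0$,
$$0\le E_{k+1}\le E_k\le Z_k<\infty,\qquad Z_{k+1}\le\theta Z_k+\kappa(E_k-E_{k+j}).$$
Then $E_k\le(1+j)Z_0\exp\big(-\frac{(1-\theta)k}{1+\kappa j}\big)$.

*Proof.* Put $T_k=Z_k+\kappa(E_k+\dots+E_{k+j-1})$. Then $T_{k+1}\le T_k-(1-\theta)Z_k$ and $\kappa E_k\le T_k\le(1+\kappa j)Z_k$. Iterate. ∎

## 3. A Bernoulli model for the Patterson–Sullivan measure

**Proposition 3.1.** Let $\mathcal A_0$ be a finite set of admissible elements. There are a probability measure $p$ on the admissible elements, positive on $\mathcal A_0$, a probability measure $\nu\ll\mu$ on $B$, and $\beta\in(0,1]$, such that
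$$\nu=\sum_\gamma p(\gamma)\gamma_*\nu,\qquad\sum_\gamma p(\gamma)\|\gamma\|^{-\beta}<\infty.$$

The moment condition concerns displacement in $X$. With cusps, no such bound is claimed for word length.

Fix a ball $K$ about $o$ that satisfies (1.1) and contains $\bar Ba_1o$. Let $t_k(x)$ be the least integer $j\ge0$ such that $xa_to\in\Gamma K$ for some $t\in[k+j,k+j+1]$. Since $o$ lies on a geodesic joining two limit points, (F1) shows that $t_k$ is finite $\mu$-almost everywhere. Also $t_1=0$ on $B$, and $t_{k+1}=t_k-1$ wherever $t_k>0$.

**Lemma 3.2.** For every ball $B'\subset N$ of radius $2e^{-k}$,
$$\int_{B'\cap\{t_k=0\}}e^{\beta_0t_{k+1}}d\mu\le Ce^{-\delta k}.$$

*Proof.* Assume the domain of integration is nonempty. Then there is $\gamma_0\in\Gamma$ with $d(xa_ko,\gamma_0o)\le C$ for all $x\in B'$. Hence $\mu\le Ce^{-\delta k}\mu_{\gamma_0o}$ on $B'$. This handles the points with $t_{k+1}=0$.

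Suppose $t_k(x)=0$ and $t_{k+1}(x)=j\ge1$. The geodesic $xa_to$ leaves $\Gamma K$ at a time in $[k,k+1]$, from some $\gamma_1K$. It next meets $\Gamma K$ at time $k+j+O(1)$, in some $\gamma_2K$.

Then $\gamma_0^{-1}\gamma_1$ lies in a fixed finite set, and $\gamma=\gamma_1^{-1}\gamma_2\in\Gamma_K$ satisfies $d(o,\gamma o)=j+O(1)$. The point $x$ lies in the shadow from $\gamma_0o$ of a ball of bounded radius about $\gamma_2o$. By (F2), these points contribute at most $Ce^{-\delta k}$ times the sum (1.1). ∎

*Proof of Proposition 3.1.* Choose a smooth $f\ge0$ on $N$ with $\{f>0\}=B$ and $|\nabla f|\le1/2$. If $\gamma^{-1}(\infty)\notin B_2$, define
$$f_\gamma(\gamma(y))=\|\gamma\|^\delta|D(\gamma,y)|^{-\delta}f(y)\qquad(y\in B),$$
and $f_\gamma=0$ outside $\gamma(B)$. Then
$$f_\gamma\mu=\|\gamma\|^\delta\gamma_*(f\mu),\qquad f_\gamma\le C,\qquad|\nabla f_\gamma|\le C/\|\gamma\|.$$
We shall write $f$ as a nonnegative combination of the $f_\gamma$.

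*Construction.* For $k\ge1$ let
$$\Gamma_k=\{\gamma\in\Gamma:\ \gamma^{-1}(\infty)\notin B_3,\ \ e^{-k-1}<\sup_{B_2}|D(\gamma,\cdot)|\le e^{-k}\}.$$
If $\gamma\in\Gamma_k$ and $x=\gamma(y)$ with $y\in B$, then $(xa_k)^{-1}\gamma=a_{-k}D(\gamma,y)\bar n_{\gamma,y}y^{-1}$ lies in a fixed compact set. By discreteness, the sets $\gamma(B)$ with $\gamma\in\Gamma_k$ have overlap at most $C$, and only finitely many of them meet $B$.

Put $h_1=f-\epsilon_0\sum_{\gamma\in\mathcal A_0}f_\gamma$, with $\epsilon_0>0$ so small that $h_1\ge0$ and $|\nabla h_1|\le1$. Define inductively
$$h_{k+1}=h_k-\epsilon\sum_{\gamma\in\Gamma_k}c_\gamma f_\gamma,\qquad c_\gamma=\inf_{\gamma(B_2)}h_k.$$
If $c_\gamma>0$, then $\gamma(B_2)\subset B$, so $\gamma$ is admissible.

Bounded overlap gives $\sum c_\gamma f_\gamma\le Ch_k$ and $\sum c_\gamma|\nabla f_\gamma|\le Ce^kh_k$. For a small fixed $\epsilon$, induction therefore gives
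$$\tfrac34h_k\le h_{k+1}\le h_k,\qquad|\nabla h_k|\le1+e^kh_k.$$
Indeed, $|\nabla h_{k+1}|\le1+2e^kh_k\le1+e^{k+1}h_{k+1}$. So $u_k=h_k+e^{-k}$ satisfies
$$|\nabla\log u_k|\le e^k,\qquad u_k/e\le u_{k+1}\le u_k.\tag{3.1}$$

*Decay of the remainder.* Put
$$E_k=\int_Bu_k\,d\mu,\qquad Z_k=\int_Bu_ke^{\beta_0t_k}d\mu.$$
Let $\{x_i\}$ be a maximal $2e^{-k}$-separated subset of $B\cap\Lambda\cap\{t_k=0\}$. Lemma 3.2 and (3.1) give
$$Z_{k+1}\le e^{-\beta_0}Z_k+Ce^{-\delta k}\sum_iu_k(x_i).\tag{3.2}$$

We claim that there is $j_0$, independent of $k$, such that for each $i$ some $\gamma_i\in\bigcup_{k\le j<k+j_0}\Gamma_j$ maps $B_2$ into the open ball of radius $e^{-k}$ about $x_i$.

Write $x_ia_k=\gamma g$, where $\gamma\in\Gamma$ and $g$ lies in a fixed compact subset of $\{g:g(0)\in\Lambda\}$. By (F3), some loxodromic element of Γ has its attracting point in $g(B)$ and its repelling point outside $\bar B_3$. A high power $h$ of it satisfies
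$$g^{-1}h(\bar B_3)\subset B,\qquad|D(g^{-1}h,\cdot)|<1\ \text{ on }\bar B_3.$$
These conditions are open in $g$. By compactness, finitely many $h$ suffice, with a uniform lower bound on $|D(g^{-1}h,\cdot)|$. Then $\gamma_i=\gamma h=x_ia_kg^{-1}h$ proves the claim.

The sets $\gamma_i(B)\subset B_2$ are disjoint and have measure at least $ce^{-\delta k}$. So there are at most $Ce^{\delta k}$ indices $i$. By (3.1), $u_k(x_i)\le C(c_{\gamma_i}+e^{-k})$. Since $\int f_{\gamma_i}d\mu\ge ce^{-\delta k}$,
$$e^{-\delta k}\sum_iu_k(x_i)\le C\int(h_k-h_{k+j_0})\,d\mu+Ce^{-k}\le C(E_k-E_{k+j_0}).$$
Now (3.2) and Lemma 2.1 give $\int h_k\,d\mu\le Ce^{-ck}$.

*Conclusion.* Let $\nu=f\mu/\mu(f)$ and $p(\gamma)=\|\gamma\|^\delta(\epsilon_0\mathbf 1_{\mathcal A_0}(\gamma)+\epsilon c_\gamma)$, where $c_\gamma=0$ outside $\bigcup_k\Gamma_k$. Since $h_k\to0$ in $L^1(\mu)$, we have $\nu=\sum p(\gamma)\gamma_*\nu$, so $p$ has mass one. Finally, $p(\Gamma_k)\le Ce^{-ck}$, which gives the moment bound. ∎

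## 4. Coding the frame flow

Enlarging $S$ only increases $\lambda(\rho)$, and Γ contains a finitely generated Zariski dense subgroup. So we may assume that $S$ generates a Zariski dense subgroup.

By (F3), choose a loxodromic $h_2\in\Gamma$ with repelling point outside $\bar B_2$, and call its attracting point $\xi_2$. Choose a loxodromic $h_1\in\Gamma$ with attracting point in $B$ and repelling point different from $s(\xi_2)$ for all $s\in S\cup\{1\}$. If $g_1,g_2$ are high powers of $h_1,h_2$, then all elements of
$$\mathcal A_0=\{g_1sg_2:\ s\in S\cup\{1\}\}$$
are admissible. Apply Proposition 3.1 to this set. For every unitary $\rho$,
$$\sum_{s\in S}|\rho(g_1sg_2)^{-1}v-\rho(g_1g_2)^{-1}v|^2=\mathcal E(\rho(g_1)^{-1}v)\ge\lambda(\rho)|v|^2.\tag{4.1}$$

Let $\omega=(\gamma_i)_{i\in\mathbb Z}$ be independent letters of law $p$, with probability $\mathbb P$ and expectation $\mathbb E$. Let $\sigma$ be the shift, and put $w_n=\gamma_1\cdots\gamma_n$. Define
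$$x^+(\omega)=\lim_nw_n(0)\in B,\qquad x^-(\omega)=\lim_k(\gamma_{-k}\cdots\gamma_0)^{-1}(\infty)\notin B_2.$$
The first limit exists by contraction, and it has law $\nu$. For the second, (2.2) shows that $\bar n_{uw,0}$ is within $C\|w\|$ of $\bar n_{w,0}$ for all admissible $u,w$. So the $k$-th term of each sequence is within $C2^{-k}$ of its limit.

Put
$$g_\omega=x^+\,\bar n[x^+,x^-]^{-1},\qquad D_n(\omega)=D(w_n,x^+(\sigma^n\omega)),\qquad R_n=-\log|D_n|,\qquad R=R_1.$$
The elements $g_\omega$ lie in a compact set. Both $w_ng_{\sigma^n\omega}$ and $g_\omega$ send $(0,\infty)$ to $(x^+,x^-)$, so they differ by an element of $L$. Evaluating $D(\cdot,0)$ identifies that element:
$$w_ng_{\sigma^n\omega}=g_\omega D_n(\omega).\tag{4.2}$$
If $\omega$ and $\omega'$ agree at the indices in $(-k,k]$, where $k\geq1$, then
$$d(g_\omega,g_{\omega'})+|R(\omega)-R(\omega')|\le C2^{-k}.\tag{4.3}$$

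We have $R_n=\sum_{j<n}R\circ\sigma^j$ and $2\le e^R\le C\|\gamma_1\|^{-1}$. Also, $R$ is within $C2^{-j}$ of a function of $\gamma_1,\dots,\gamma_j$, and such a function is independent of $R\circ\sigma^j$. Therefore
$$\mathbb Ee^{\beta R_n}\le C^n,\qquad\mathrm{Var}\,R_n\le Cn.\tag{4.4}$$

Let $\bar R=\mathbb ER$, and let $\mathbb P^*=\bar R^{-1}\,\mathbb P\otimes ds$ on $\{(\omega,s):0\le s<R(\omega)\}$. Let $d\vartheta$ be the Haar probability measure on $M$. By Cauchy–Schwarz, an event that depends only on $\omega$ satisfies $\mathbb P^*(\cdot)\le C\,\mathbb P(\cdot)^{1/2}$.

**Lemma 4.1.** The map $(\omega,s,\vartheta)\mapsto\Gamma g_\omega\vartheta a_s$ sends $\mathbb P^*\otimes d\vartheta$ to $m$.

*Proof.* By (4.2), the map intertwines a measure preserving suspension flow with the frame flow. So the image measure is $A$-invariant, and it is clearly $M$-invariant. Since $x^+$ has law $\nu\ll\mu$, (F1) shows that almost every forward orbit equidistributes to $m$ in $\Gamma\backslash G/M$. By invariance and bounded convergence, the two measures agree on $\Gamma\backslash G/M$. Both are $M$-invariant, so they are equal. ∎

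**Lemma 4.2.** There are $c>0$ and $l_0$ such that the following hold. Here $f$ is any real linear map from $\mathfrak g_{-1}$, respectively $\mathfrak g_1$, to a Hilbert space, and $|f|$ is its Hilbert–Schmidt norm.

(a) If $l\ge l_0$, $x\in\bar B$, and $u,u'$ are independent copies of $w_l$, then
$$\mathbb E\,|f(V(\bar n_{u,x})-V(\bar n_{u',x}))|^2\ge c|f|^2.$$

(b) If $w$ is admissible and $y\in\bar B$, then
$$\int|f(U(w(y)^{-1}w(y')))|^2\,d\nu(y')\ge c\|w\|^2|f|^2.$$

*Proof.* By summing over coordinates, it suffices to treat real linear forms $f$ of norm one.

The support of the law of $x^+$ is mapped into itself by $\mathcal A_0$, and that of $x^-$ by $\mathcal A_0^{-1}$. An automorphism that maps a Zariski closed set into itself maps it onto itself. So the Zariski closures of both supports are invariant under $\langle\mathcal A_0\rangle$. This group contains $g_1\langle S\rangle g_1^{-1}$ and is therefore Zariski dense. Hence both supports are Zariski dense in $\partial X$.

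(a) The rational function $\xi\mapsto f(V(\bar n[x,\xi]))$ is nonconstant. So it has positive variance under the law of $x^-$. By compactness, the variance is bounded below uniformly in $x$ and $f$. Since $(\gamma_{1-l}\cdots\gamma_0)^{-1}(\infty)\to x^-$ uniformly, (a) follows.

(b) By (2.3), $U(w(y)^{-1}w(y'))=\mathrm{Ad}(D(w,y))\,U(g(y'))$, where $g=\bar n[y,\xi]y^{-1}$ and $\xi=w^{-1}(\infty)$. On $\mathfrak g_1$, the map $\mathrm{Ad}(D(w,y))$ is a similarity of ratio at least $c\|w\|$. For each unit form $f'$, the rational function $f'(U(g(\cdot)))$ is nonzero, so its $L^2(\nu)$ norm is positive. This norm is continuous in $(f',y,\xi)$, which ranges over a compact set because $y\in\bar B$ and $\xi\notin B_2$. ∎

## 5. One contraction estimate for all frequencies and all twists

Fix an $M$-invariant inner product on $\mathfrak g_0$ for which the generator of $a_t$ is a unit vector orthogonal to $\mathrm{Lie}(M)$. Let $(L_i)$ be an orthonormal basis.

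Let $\rho$ and $\pi$ be commuting unitary representations of Γ and $L$ on a Hilbert space $\mathcal H$. Suppose that $\pi$ is norm continuous and that, for some $q\ge0$,
$$\sum_i|d\pi(L_i)v|^2=q^2|v|^2\qquad(v\in\mathcal H).\tag{5.1}$$
In particular, $d\pi$ sends unit vectors of $\mathfrak g_0$ to operators of norm at most $q$. For admissible $w$ and $F\in C^1(\bar B,\mathcal H)$, put
$$T_wF(x)=\rho(w)^{-1}\pi(D(w,x))^{-1}F(w(x)),\qquad P=\sum_\gamma p(\gamma)T_\gamma.$$
Then $T_{w'}T_w=T_{ww'}$, so $P^n=\mathbb E\,T_{w_n}$.

**Proposition 5.1.** If $|F|\le1$ and $|\nabla F|\le q$, then
$$\|P^nF\|_{L^2(\nu)}\le C\exp\big(-cn(\lambda(\rho)+\min(1,q^2))\big).$$

*Proof.* For any $F\in C^1(\bar B,\mathcal H)$, bounded distortion gives
$$|T_wF(x)|=|F(w(x))|,\qquad|\nabla T_wF|(x)\le\|w\|\,|\nabla F|(w(x))+Cq|F(w(x))|.\tag{5.2}$$
Put $E(F)=\int|F|^2d\nu$. Stationarity gives $\mathbb E\,E(T_{w_l}F)=E(F)$. Hence
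$$\Delta:=E(F)-E(P^lF)=\mathbb E\,E(T_{w_l}F-P^lF)\ge0.\tag{5.3}$$

In Steps 1–4 we assume $q>0$. We use a large $l\ge l_0$ and a small $\eta\in(0,1)$, to be fixed in Step 4. Until then the constants do not depend on $l$ or $\eta$. Put $r=\eta/\max(1,q)$ and $F'=P^lF$.

**Step 1: stopping at scale $r$.** Let $\tau$ be the first index with $\|w_\tau\|\le r$. Put $W=w_\tau$, and let $Y=r/\|W\|\ge1$ be the overshoot. Define $W'=\gamma_{l+1}\cdots\gamma_{\tau'}$ and $Y'$ in the same way from the letters $\gamma_{l+1},\gamma_{l+2},\dots$. Then $\tau'\ge\tau$, so
$$w_lW'(\bar B)\subset W(\bar B).\tag{5.4}$$
We claim that
$$\mathbb EY^\beta\le C,\qquad\mathbb E[Y'^\beta\mid\gamma_1,\dots,\gamma_\tau]\le C+2^{-\beta l}Y^\beta.\tag{5.5}$$
By (2.5),
$$Y^\beta\le C\sum_{j\ge0}\mathbf 1_{\|w_j\|>r}\,(r/\|w_j\|)^\beta\,\|\gamma_{j+1}\|^{-\beta}.$$
In each term the last factor is independent of the others and has finite mean. The remaining factors sum to at most $\sum_{i\geq0}2^{-\beta i}$. This proves the first bound.

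On $\{\tau'>\tau\}$, the same argument applies to $Y'$ conditionally, because its last letter comes after time $\tau$. On $\{\tau'=\tau\}$ we have $W=w_lW'$, so $Y'\le2^{-l}Y$. This proves (5.5).

**Step 2: a stronger norm.** Put
$$\mathsf a(w)=\sup_{w(\bar B)}|F|^2,\qquad\mathsf b(w)=q^{-2}\sup_{w(\bar B)}|\nabla F|^2,\qquad Z(F)=\mathbb E\big[Y^\beta(\mathsf a(W)+\mathsf b(W))\big].$$
If $y$ has law $\nu$ and is independent of $W$, then $W(y)$ has law $\nu$, by the strong Markov property. Points of $W(\bar B)$ are joined inside it by horizontal paths of length at most $2r$, and $rq\le\eta$. Hence
$$E(F)\le\mathbb E\,\mathsf a(W)\le Z(F),\qquad\mathbb E\,\mathsf a(W)\le2E(F)+8\eta^2Z(F).\tag{5.6}$$
By (5.2), Jensen's inequality and (5.4), we have $Z(F')\le C\,\mathbb E[Y'^\beta(\mathsf a(W)+4^{-l}\mathsf b(W))]$. So (5.5) gives
$$Z(F')\le C2^{-\beta l}Z(F)+C\,\mathbb E\,\mathsf a(W)\le CZ(F).\tag{5.7}$$

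**Step 3: cancellation.** Take independent random variables $W',y,y',u,u'$, where $y,y'$ have law $\nu$ and $u,u'$ are copies of $w_l$. Put
$$x=W'(y),\qquad x'=W'(y'),\qquad t=\|W'\|,\qquad U=U(x^{-1}x').$$
Each of $x,x'$ has law $\nu$, and $d_N(x,x')\le2t$. Define
$$e_u=|T_uF(x)-F'(x)|+|T_uF(x')-F'(x')|,\qquad h_u=D(u,x')^{-1}D(u,x).$$
By (5.3), $\mathbb Ee_u^2\le4\Delta$. Since $\rho$ and $\pi$ are unitary and commute,
$$|\pi(h_u)T_uF(x)-T_uF(x')|=|F(u(x))-F(u(x'))|\le2^{1-l}qt\,\mathsf b(uW')^{1/2}.$$
Therefore
$$|\pi(h_u)F'(x)-F'(x')|\le e_u+2^{1-l}qt\,\mathsf b(uW')^{1/2}.\tag{5.8}$$

We have $t\le\eta$ and $qt\le\eta$. So for small $\eta$, (2.3) and (2.4) give
$$\big\|\pi(h_u)-1+d\pi([V(\bar n_{u,x}),U])\big\|\le C(qt^2+q^2t^2)\le C\eta qt.$$
Apply (5.8) to $u$ and to $u'$, and subtract to eliminate $F'(x')$. With $V=V(\bar n_{u,x})-V(\bar n_{u',x})$, we obtain
$$|d\pi([V,U])F'(x)|^2\le C(e_u^2+e_{u'}^2)+Cq^2t^2\Big(4^{-l}\big(\mathsf b(uW')+\mathsf b(u'W')\big)+\eta^2|F'(x)|^2\Big).$$

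Condition on $(W',y)$. Then $x$ and $t$ are fixed, while $V$ and $U$ are independent. Let $(V_i)$ and $(U_j)$ be orthonormal bases of $\mathfrak g_{-1}$ and $\mathfrak g_1$. By both parts of Lemma 4.2, the conditional mean of the left side is at least
$$ct^2\sum_{i,j}|d\pi([V_i,U_j])F'(x)|^2\ge cq^2t^2|F'(x)|^2.$$
The last inequality uses (2.1) and (5.1). For small $\eta$ the $\eta^2$ term can be absorbed, and we get
$$|F'(x)|^2\le C\,\mathbb E\big[(qt)^{-2}e_u^2+4^{-l}\mathsf b(uW')\ \big|\ W',y\big].$$

We use this on $\{Y'\le2^l\}$, where $t\ge2^{-l}r$. Note that $\mathbb E\,\mathsf b(uW')\le Z(F)$ by (5.4). The complementary event contributes at most $2^{-\beta l}Z(F')$ to $E(F')=\mathbb E|F'(x)|^2$. With (5.7), this gives
$$E(F')\le C4^l(rq)^{-2}\Delta+C2^{-\beta l}Z(F).\tag{5.9}$$

**Step 4: iteration.** Insert $E(F)=E(F')+\Delta$ and (5.9) into (5.6), and then use the first inequality of (5.7). This gives
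$$Z(F')\le C(2^{-\beta l}+\eta^2)Z(F)+C4^l\eta^{-2}\min(1,q^2)^{-1}\Delta.$$
Fix $\eta$ and $l$ so that the first coefficient is at most $1/2$.

If $|F|\le1$ and $|\nabla F|\le q$, then $Z(F)\le C$ by (5.5). Apply Lemma 2.1 to $E(P^{lk}F)$ and $Z(P^{lk}F)$. Since $E(P^nF)$ decreases in $n$, we obtain
$$E(P^nF)\le Ce^{-cn\min(1,q^2)}.\tag{5.10}$$

**Step 5: small frequencies.** Write $\lambda=\lambda(\rho)$. Suppose $0\le q<q_0:=\epsilon\sqrt\lambda$, where $\epsilon$ is a small constant. Take $l=1$ in (5.3), and put
$$\tilde Z(F)=\sup|F|^2+q_0^{-2}\sup|\nabla F|^2.$$
By (5.2), $\tilde Z(PF)\le\frac12\tilde Z(F)+C\sup|F|^2$.

For $\gamma\in\mathcal A_0$, the elements $D(\gamma,x)$ lie in a fixed compact subset of the connected group $L$. Thus $\|\pi(D(\gamma,x))-1\|\le Cq$, and
$$|T_\gamma F(x)-\rho(\gamma)^{-1}F(0)|^2\le Cq_0^2\tilde Z(F).$$
Also $E(T_\gamma F-PF)\le\Delta/p(\gamma)$. So (4.1) gives $\lambda|F(0)|^2\le C\Delta+Cq_0^2\tilde Z(F)$. It follows that
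$$\sup|F|^2\le C\lambda^{-1}\Delta+C\epsilon^2\tilde Z(F).$$
For a small fixed $\epsilon$ we obtain $\tilde Z(PF)\le\frac34\tilde Z(F)+C\lambda^{-1}\Delta$. The function in the statement has $\tilde Z(F)\le2$, so Lemma 2.1 gives $E(P^nF)\le Ce^{-c\lambda n}$.

This proves the proposition when $q<\epsilon\sqrt\lambda$. When $q\ge\epsilon\sqrt\lambda$ and $q>0$, it follows from (5.10), because $\lambda\le4|S|$. The case $q=\lambda=0$ is trivial. ∎

## 6. Proof of Theorem A

Decreasing $\alpha$ is harmless, so assume $\alpha\le\beta/20$. Assume also $\|\phi\|_\alpha,\|\psi\|_\alpha\le1$. Put $\lambda_*=1$ if $\psi$ has mean zero on all $M$-orbits, and $\lambda_*=\lambda(\rho)$ otherwise.

For $n\ge0$ and $t\in\mathbb R$, define
$$I_n(t)=\mathbb E\int_0^{R}\!\!\int_M\mathbf 1_{R_n\le s+t<R_{n+1}}\,\langle\phi(g_\omega\vartheta a_{s+t}),\psi(g_\omega\vartheta a_s)\rangle\,d\vartheta\,ds.$$
By Lemma 4.1, $\sum_nI_n(t)=\bar R\,\mathrm{Cor}_{\phi,\psi}(t)$ for $t\ge0$. Changing $t$ by $h$ changes the indicator on a set of $s$ of length at most $2|h|$. So $|I_n(t+h)-I_n(t)|\le C|h|^\alpha$ for $|h|\le1$.

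### 6.1 Laplace transforms

Let $\mathcal H=L^2(M;H)$, with $\rho$ acting on values. This does not change $\lambda(\rho)$. Let $\pi_z(\vartheta a_s)$ be $e^{-zs}$ times left translation by $\vartheta$. For $|\mathrm{Re}\,z|\le\alpha$, define $\Phi(\omega),\Psi(\omega)\in\mathcal H$ by
$$\Phi(\omega)(\vartheta)=\int_0^Re^{-zs}\phi(g_\omega\vartheta a_s)\,ds,\qquad\Psi(\omega)(\vartheta)=\int_0^Re^{\bar zs}\psi(g_\omega\vartheta a_s)\,ds.$$
Using (4.2) and substituting $s'=s+t-R_n$, we find
$$J_n(z):=\int_{\mathbb R}I_n(t)e^{-zt}dt=\mathbb E\,\langle\rho(w_n)\pi_z(D_n)\Phi(\sigma^n\omega),\Psi(\omega)\rangle.$$

Define $\Phi^k$ and $\Psi^k$ by replacing all letters with index outside $(-k,k]$ by a fixed letter. Let $J_n^k$ be the resulting expression. Right translation by $\vartheta a_s$ has Lipschitz constant at most $Ce^{2s}$. So (4.3) gives
$$|\Phi|\le Ce^{4\alpha R},\qquad|\Phi-\Phi^k|\le C2^{-\alpha k}e^{4\alpha R},$$
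and the same bounds hold for $\Psi$. By (4.4) and Hölder's inequality,
$$|J_n(z)|\le Ce^{C|\mathrm{Re}\,z|n},\qquad|J_n(z)-J_n^k(z)|\le C2^{-\alpha k}e^{C|\mathrm{Re}\,z|n}.\tag{6.1}$$

For $n\ge2k$, average first over the letters $\gamma_{k+1},\dots,\gamma_{n-k}$. Since $\pi_z(D)^*=\pi_{-\bar z}(D)^{-1}$, this gives
$$J_n^k(z)=\mathbb E\,\langle\Xi,(P^{n-2k}F)(y)\rangle.\tag{6.2}$$
Here $P$ and $T_w$ are formed with $\pi_{-\bar z}$, and
$$F=T_{w_k}\Psi^k(\omega),\qquad y=x^+(\sigma^{n-k}\omega),\qquad\Xi=\big(\rho(w_k)\pi_z(D_k)\,\Phi^k\circ\sigma^k\big)(\sigma^{n-k}\omega).$$
In the definition of $F$, the vector $\Psi^k(\omega)$ is regarded as a constant function on $\bar B$.

The function $F$ depends on letters of index at most $k$. The pair $(\Xi,y)$ depends on letters of index greater than $n-k$. So they are independent, their joint law does not depend on $n$, and $y$ has law $\nu$.

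Now let $z=ib$. Decompose $\mathcal H$ orthogonally into eigenspaces of the Casimir operator of $M$. On each of them (5.1) holds, with $q^2$ equal to $b^2$ plus the eigenvalue. Since $M$ is compact and connected, the eigenvalue is at least $c$ except on the constants.

By (5.2), a constant function $v$ in one eigenspace satisfies $|T_wv|=|v|$ and $|\nabla T_wv|\le Cq|v|$. So Proposition 5.1 applies to each component of $F$. Take $k=\lfloor n/3\rfloor$, and use Cauchy–Schwarz in (6.2) together with (6.1). We obtain
$$|J_n(ib)|\le C\exp\big(-cn(\lambda_*+\min(1,b^2))\big).\tag{6.3}$$

### 6.2 Proof of (a)

Let $\chi$ be a smooth probability density supported in $[-1,1]$, and let $\chi_h=h^{-1}\chi(\cdot/h)$. Apply Fourier inversion to $I_n*\chi_h$, treating $|b|\le1$ and $|b|>1$ separately. For $n\ge1$, (6.3) gives
$$|I_n(t)|\le Ch^\alpha+Cn^{-1/2}e^{-c\lambda_*n}+Ch^{-1}e^{-cn}.$$
Take $h=e^{-cn/2}$ and decrease $c$. Then
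$$|I_n(t)|\le Cn^{-1/2}e^{-c\lambda_*n}.\tag{6.4}$$

We may assume $t\ge1$. Let $\mathbf n(\omega,s)$ be the index with $R_{\mathbf n}\le s+t<R_{\mathbf n+1}$. Trivially $|I_n(t)|\le\bar R\,\mathbb P^*(\mathbf n=n)$.

If $\mathbf n<n$, then $R_n>t$. If $\mathbf n>n$, then $R_n\circ\sigma\le t$. Apply Markov's and Chebyshev's inequalities with (4.4), and recall that $\mathbb P^*\le C\,\mathbb P^{1/2}$. For a small fixed $\epsilon$ and all $u\ge1$, we get
$$\mathbb P^*(\mathbf n<\epsilon t)\le Ce^{-ct},\qquad\mathbb P^*\big(|\mathbf n-t/\bar R|>u\sqrt t\big)\le Cu^{-1/2}.$$
At most $3u\sqrt t$ indices remain, and all of them are at least $\epsilon t$. Using (6.4) for these,
$$|\mathrm{Cor}_{\phi,\psi}(t)|\le Ce^{-ct}+Cu^{-1/2}+Cue^{-c\lambda_*t}.$$
The choice $u=e^{c\lambda_*t/2}$ proves (a).

### 6.3 Proof of (b)

Averaging over $M$ is an orthogonal projection that commutes with the flow and is bounded on $C^\alpha$. By the last assertion of (a), we may therefore assume that $\phi$ and $\psi$ are $M$-invariant. The operator in (6.2) is then $P_{\bar z}$, where
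$$P_zF(x)=\sum_\gamma p(\gamma)|D(\gamma,x)|^zF(\gamma(x)).$$
Since $R_n\ge n\log2$, the series $J=\sum_nJ_n$ converges for $0<\mathrm{Re}\,z\le\alpha$. There it is the absolutely convergent Laplace transform of $I=\sum_nI_n$. We continue it to a strip.

*Near zero.* Let $P_z$ act on functions that are Lipschitz for the horizontal path metric of $\bar B$. By the moment bound, $P_z$ is holomorphic in $z$ near $0$. The operator $P_0$ fixes constants and contracts the Lipschitz seminorm by a factor $1/2$.

Analytic perturbation theory gives $b_0\in(0,\alpha/2)$ and a holomorphic eigenvalue $\ell(z)=\overline{\ell(\bar z)}$ on $|z|<2b_0$, such that
$$\ell(0)=1,\qquad\ell'(0)=-\bar R,\qquad\|(P_z-\ell(z))P_z^j\|\le C(3/4)^j.$$
Use (6.2) for $n$ and $n+1$, with the same $k=\lfloor n/3\rfloor$. By bounded distortion and (4.4),
$$|J_{n+1}^k-\ell J_n^k|\le C(3/4)^{n-2k}e^{C|\mathrm{Re}\,z|k}.$$
After shrinking $b_0$, (6.1) then gives $|J_{n+1}-\ell J_n|\le Ce^{-cn}$ on the disc. Therefore
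$$(1-\ell)J=J_0+\sum_{n\ge0}(J_{n+1}-\ell J_n)$$
extends to a bounded holomorphic function on the disc. For small $b_0$, so does $zJ(z)$.

*Away from zero.* Let $|b|\ge b_0$. On the disc $|z-ib|\le b_0/2$ we have $|J_n|\le Ce^{Cn}$. On its vertical diameter, (6.3) gives $|J_n|\le Ce^{-cn}$. Apply the two-constants theorem in each half disc. It gives $\epsilon_1\in(0,b_0/2)$, independent of $b$ and $n$, such that $|J_n(a+ib)|\le Ce^{-cn/2}$ for $|a|\le\epsilon_1$.

*Inversion.* Thus $J$ continues to $|\mathrm{Re}\,z|\le\epsilon_1$. It has at most a simple pole at $0$ and is bounded away from that point. Invert the Laplace transform of $I*\chi_h$ and move the contour to $\mathrm{Re}\,z=-\epsilon_1/2$. For $t\ge1$ and $h\le1$ this gives
$$\bar R\,\mathrm{Cor}_{\phi,\psi}(t)=\mathrm{Res}_0J+O\big(h^\alpha+h^{-1}e^{-\epsilon_1t/2}\big).$$
Take $h=e^{-\epsilon_1t/4}$. The correlation then converges exponentially fast, and by ergodicity its limit is $m(\phi)\overline{m(\psi)}$. ∎

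## 7. Proof of Theorem B

Let $v$ be a unit vector with $\mathcal E(v)\le\epsilon^2$. Put $\mathsf d(\gamma)=|\rho(\gamma)v-v|$. This function is symmetric and subadditive, and $\mathsf d(\gamma)\le\epsilon|\gamma|_S$, where $|\cdot|_S$ is word length.

Choose $s_0$ with $\mathbb P^*(s>s_0)\le0.01$. Let $\mathcal K\subset G$ be a compact set containing all $g_\omega\vartheta a_s$ with $0\le s\le s_0$. Choose $\zeta\in C_c^\infty(G)$ with $\zeta\ge0$ and $\sum_\gamma\zeta(\gamma^{-1}g)\le1$, with equality on $\mathcal K$. Put
$$\phi(g)=\sum_\gamma\zeta(\gamma^{-1}g)\rho(\gamma)v.$$
Then $\phi\in C^\alpha(\rho)$, $\|\phi\|_\alpha\le C$ and $|\phi|\le1$. On $\mathcal K$ we have $|\phi-v|\le C\epsilon$.

Let $0\le t\le T$. The suspension flow preserves $\mathbb P^*$. So with probability at least $0.98$, both $s$ and $s+t-R_{\mathbf n}$ are at most $s_0$. On that event, (4.2) shows that the integrand of $\mathrm{Cor}_{\phi,\phi}(t)$ has real part
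$$1-\tfrac12\mathsf d(w_{\mathbf n})^2+O(\epsilon).$$
Also $\mathbf n\le n:=\lceil1+T/\log2\rceil$. It therefore suffices that $\epsilon$ and
$$\mathbb P\big(\max_{j\le n}\mathsf d(w_j)>1/2\big)\tag{7.1}$$
be smaller than a fixed constant. For fixed $T$, (7.1) tends to zero with $\epsilon$, uniformly in $\rho$. This proves the first assertion.

Now let Γ be convex cocompact. We show that (7.1) is at most $Cn\epsilon^2$, which proves the second assertion. The argument uses a sector condition for centred random walks (compare [Ma]). Word length is comparable to displacement in $X$, so $\mathbb E|\gamma_1|_S^2<\infty$.

*The walk is centred.* Let $\chi:\Gamma\to\mathbb C$ be a homomorphism. A partition of unity gives a smooth function $\Theta$ on $X$ with $\Theta(\gamma y)=\Theta(y)+\chi(\gamma)$. Its derivative along geodesics is a function on $\Gamma\backslash G/M$ that is odd under reversal of direction. The measure $m$ is compactly supported and invariant under reversal, so this function has integral zero. By Lemma 4.1 and (4.2),
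$$0=\mathbb E[\Theta(\gamma_1g_{\sigma\omega}o)-\Theta(g_\omega o)]=\mathbb E\chi(\gamma_1).$$

*The sector condition.* Let $Q=\mathbb E\rho(\gamma_1)^{-1}$. For $v'\in H$, put $b(\gamma)=\langle\rho(\gamma)v'-v',v\rangle$ and $\eta=\epsilon\,\mathcal E(v')^{1/2}$. Then
$$|b(\gamma\gamma')-b(\gamma)-b(\gamma')|=|\langle(\rho(\gamma')-1)v',(\rho(\gamma)^{-1}-1)v\rangle|\le|\gamma|_S|\gamma'|_S\,\eta.$$
So for any word $\gamma=s_1^{\pm1}\cdots s_j^{\pm1}$, we have $|b(\gamma)-\sum\pm b(s_i)|\le Cj^2\eta$.

Apply this to finitely many relators whose exponent vectors generate the kernel of $\mathbb Z^S\to\Gamma^{\mathrm{ab}}$. It follows that $b|_S$ is within $C\eta$ of the restriction of some homomorphism $\chi$. Hence $|b(\gamma)-\chi(\gamma)|\le C|\gamma|_S^2\eta$ for all $\gamma$. Taking expectations at $\gamma=\gamma_1^{-1}$ gives
$$|\langle(1-Q)v',v\rangle|\le C\epsilon\,\mathcal E(v')^{1/2}.\tag{7.2}$$

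*The diffusive bound.* The quantity $|v'|^2-|Qv'|^2$ is the variance of $\rho(\gamma_1)^{-1}v'$. Since $g_1Sg_1^{-1}$ generates Γ, the identity in (4.1) shows that this variance is at least $c\,\mathcal E(v')$.

Put $X_j=\frac12\mathbb E\,\mathsf d(w_j)^2=\mathrm{Re}\langle v-Q^jv,v\rangle$. Then $1-|Q^jv|^2\le2X_j$. By (7.2), Cauchy–Schwarz and telescoping,
$$X_j\le C\epsilon\sum_{i<j}\mathcal E(Q^iv)^{1/2}\le C\epsilon\sqrt j\,(1-|Q^jv|^2)^{1/2}\le C\epsilon\sqrt{jX_j}.$$
Thus $X_j\le Cj\epsilon^2$. So $\mathbb P(\mathsf d(w_j)>1/4)\le Cn\epsilon^2$ for all $j\le n$, and we may assume that this bound is at most $1/2$.

Finally we use Ottaviani's argument. Suppose $j\le n$ is the first index with $\mathsf d(w_j)>1/2$. The independent increment satisfies $\mathsf d(w_j^{-1}w_n)\le1/4$ with probability at least $1/2$, and in that case $\mathsf d(w_n)>1/4$. So (7.1) is at most $2\,\mathbb P(\mathsf d(w_n)>1/4)\le Cn\epsilon^2$. ∎

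## 8. Proofs of the corollaries

*Proof of Corollary C.* Let Γ act on $\ell^2(\Gamma'\backslash\Gamma)=\mathbb C\oplus\ell_0^2$ by right translation. The map $\phi\mapsto\tilde\phi$ identifies functions on the cover with equivariant maps. It identifies the correlation on the cover with $\mathrm{Cor}_{\tilde\phi,\tilde\psi}$.

Apply Theorem A(b) to the first summand and Theorem A(a) to the second. Since $\lambda_1\le4|S|$, this gives (1.3). If $\inf\lambda_1=0$ over a family, then Theorem B applied to $\ell_0^2$ rules out any uniform decay. ∎

*Proof of Corollary D.* We use two expansion theorems for a finitely generated subgroup of $\mathrm{SL}_k(\mathbb Z)$.

* If the identity component of its Zariski closure is perfect, its Cayley graphs modulo square-free integers are expanders [SGV, Theorem 1].
* If its Zariski closure is simple, its Cayley graphs modulo all positive integers are expanders [HS, Théorème 2]. We need only the absolutely almost simple case.

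By restriction of scalars, regard $\tilde\Gamma$ as a subgroup of $\mathrm{SL}_{d[\mathbb K:\mathbb Q]}(\mathbb Z)$. The identity component of its Zariski closure lies in the product of the Galois conjugates of $\mathbf G$ and surjects onto each factor. Its radical therefore projects trivially to each factor. So this component is semisimple, and hence perfect.

Every nonzero ideal $\mathfrak q$ contains a positive integer $q$, which can be taken square-free if $\mathfrak q$ is square-free. Functions on $\Gamma'\backslash\Gamma$ pull back to the quotient of $\tilde\Gamma$ modulo $q$. Thus, in each case of the statement, $\lambda_1(\Gamma')$ is bounded below. Corollary C applies. ∎
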